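\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\y}{\mathbf y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sumr}{\sideset{}{^*}\sum}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}

\begin{document}

\title{Integers that are signed sums of a square and two fourth powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that almost every integer represented modulo $16$ by $x^2-y^4-z^4$ is represented over the integers, and likewise for $x^2+y^4-z^4$. The values of each polynomial therefore have density $5/8$. This settles, for the exponents $(2,4,4)$, the density question that remains open for sums of three cubes. The main step is an asymptotic formula for a second moment which the method of Hooley's $\Delta$ function bounds only up to a power of $\log\log N$. \end{abstract}

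\maketitle

When the exponents of a diagonal equation in three variables have reciprocals summing to $1$, each dyadic range of the variables is expected to supply a bounded number of solutions. If the equation is indefinite there are infinitely many ranges to try, and the basic question is whether almost every integer allowed by congruences is represented. For sums of three cubes this is a weak form of a conjecture of Heath-Brown~\cite{HB92}, and it is open. We answer the question for the exponents $(2,4,4)$:

\begin{thm}\label{main} As $N\to\infty$, each of the following holds for all but $o(N)$ integers $n$ with $|n|\le N$.
\begin{enumerate}
\item If $n\not\equiv 5,6,10,11,12,13 \pmod{16}$, then $n=x^2-y^4-z^4$ for some positive integers $x,y,z$.
\item If $n\not\equiv 6,7,11,12,13,14 \pmod{16}$, then $n=x^2+y^4-z^4$ for some positive integers $x,y,z$.
\end{enumerate}
\end{thm}

The excluded classes are not represented modulo $16$, so both sets of values have density exactly $5/8$. Replacing $n$ by $-n$ covers the other indefinite choices of signs. The proof gives no rate for the $o(N)$ and says nothing about an individual $n$.

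Earlier work on these exponents proceeds by bounding the number of solutions of
\begin{equation}\label{six} x_1^2-x_2^2=y_1^4+y_2^4-y_3^4-y_4^4 \end{equation}
with $x_i\le P^2$ and $y_i\le P$. Since $x_1+x_2$ divides the right side, this number is controlled by an average of Hooley's function $\Delta(n)=\max_u\#\{d\mid n: e^u<d\le e^{u+1}\}$, see~\cite{Hooley}. The method was developed by Tenenbaum~\cite{Ten} and Robert~\cite{Robert}. After the work of Koukoulopoulos and Tao~\cite{KT} and of de la Bret\`eche and Tenenbaum~\cite{LBT}, it produces $\gg N(\log\log N)^{-C}$ represented integers of size at most $N$, for a constant $C$. (These papers take positive coefficients, but \eqref{six} is the same for every choice of signs.) The mean value of $\Delta$ is unbounded, so this method necessarily loses a factor tending to infinity.

To reach almost all $n$ one needs an asymptotic formula for \eqref{six}. The passage from such a formula to a density theorem, by computing a variance over many dyadic ranges, is due to Ghosh and Sarnak~\cite{GS} for Markoff surfaces and to Diaconu~\cite{Diaconu} and Wang~\cite{Wang} for three cubes, where the required formula is known only conditionally. We prove the formula for \eqref{six} in Lemma~\ref{count}, with the $y_i$ restricted to a set of positive density defined by having prime factors in certain ranges.

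The difficulty is to count divisors of size $P^2$ of the right side $h$ of \eqref{six}. We first show that $h$ is well distributed to moduli up to $P^2(\log P)^{-A}$ for a large $A$. If $h$ has about $2\log\log P$ prime factors or more, its divisors are evenly spread on the logarithmic scale, so the count can be moved to a more convenient size. Among the other $h$, the only factorizations that matter are those in which exactly one factor has a long gap in its prime factors.

These factorizations are excluded by positivity. In the Fourier expansion of the number of $h$ divisible by $d$, every term is nonnegative. The contribution of moduli without a gap slightly below $P^2$ is thus nonnegative, and so is the contribution of moduli with a gap slightly above $P^2$. Exchanging $d$ and $h/d$ shows that the two contributions add up to $o(1)$, so both are small. Removing a prime factor from the $y_i$ then carries this conclusion to all the remaining moduli.

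Several of the tools are borrowed. Removing a prime factor from the variable of a Weyl sum is central to Vaughan's iterative method~\cite{V89}, and Br\"udern and Wooley~\cite{BW} use such factorizations to rescale moments over major arcs. The use of the large sieve in Lemma~\ref{level} goes back to Linnik. The device of removing a prime from a divisor, in Lemma~\ref{window}, is similar to one of Heath-Brown~\cite{HB10}. Lemma~\ref{derivative} adapts the differential inequalities of Hall and Tenenbaum~\cite{HT}. In Lemma~\ref{rich} we detect a condition on the number of prime factors by an exponential weight and then apply \cite[Theorem 3.1]{LBT}, as Sawin~\cite{Sawin} does to avoid a power of $\log\log N$ in a problem on unit fractions.

\section{Proof}

We write $e(t)=e^{2\pi it}$, and $\tau(n)$, $\omega(n)$ for the numbers of divisors and of distinct prime factors of $|n|$. The symbols $\sum^*$ and $\sum^\flat$ restrict a sum to reduced residues and to squarefree integers. Put
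\[ h=h(\y)=y_1^4+y_2^4-y_3^4-y_4^4,\qquad S(q,a)=\sum_{y \bmod q}e(ay^4/q),\qquad \fa(q)=q^{-5}\sumr_{a\bmod q}|S(q,a)|^4 .\]
For $(a,q)=1$ we have $S(q,a)\ll q^{3/4}$, and $|S(q,a)|\le3\sqrt q$ if $q$ is prime \cite[Theorem 4.2 and Lemma 4.3]{V97}. So the multiplicative function $\fa$ satisfies $\fa(p)\ll p^{-2}$ and $\fa(p^j)\ll p^{-j}$, and $\sum_q\fa(q)$ converges. The density of $\y\in\mathbb Z^4$ with $d\mid h$ is $\varrho(d)=\sum_{qr=d}\fa(q)/r$. In particular $\varrho(p)\ge1/p$ and $\varrho(p^j)\ll jp^{-j}$.

By \cite{SW}, only $o(V^2)$ solutions of $h=0$ in $[1,V]^4$ have $\{y_1,y_2\}\ne\{y_3,y_4\}$. In particular there are $O(V^2)$ solutions in all, which we use without comment.

\begin{lemma}\label{NT} Let $F\ge0$ satisfy $F(mn)\le\tau(m)^2F(n)$ for all coprime $m,n$. Then for large $V$, uniformly in $F$,
\[ \sum_{\y\in[1,V]^4,\ h\ne0}F(|h|)\ll\frac{V^4}{\log V}\sumf_{n\le4V}\frac{F(n)}n .\]
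\end{lemma}

\begin{proof} The theorem \cite[Theorem 3.1]{LBT} applies to all $F\ge 0$ with $F(mn)\le\min(A^{\Omega(m)},Bm^\varepsilon)F(n)$ for coprime $m,n$, where $A,B$ are fixed, $\varepsilon$ is small, and $\Omega$ counts prime factors with multiplicity. Our $F$ is of this kind. For the single primitive irreducible polynomial $h$, the theorem bounds the left side by
\[ \ll V^4\prod_{4<p\le V}(1-\varrho(p))\sum_{n\le4V}F(n)\varrho(n).\]
(It is stated with the density of exact divisibility by $n$, which is at most $\varrho(n)$.) The product is $\ll1/\log V$. Since $\sum\tau(m)^2\varrho(m)$ converges over squarefull $m$, we may restrict to squarefree $n$. Finally, insert $\varrho(n)=\sum_{qr=n}\fa(q)/r$ and use the convergence of $\sum^\flat\tau(q)^2\fa(q)$. \end{proof}

For $1\le U\le V^4$ there are $\ll V^4U^{-1/4}$ points $\y\in[1,V]^4$ with $|h|\le 2V^4/U$, as one sees by fixing $y_2,y_3,y_4$. Lemma~\ref{NT} and Cauchy--Schwarz thus give the following bounds for sums over $\y\in[1,V]^4$:
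\begin{equation}\label{tau} \sum_{h\ne0}\tau(h)\ll V^4\log V,\quad \sum_{h\ne0}\tau(h)^2\ll V^4(\log V)^3,\quad \sum_{0<|h|\le2V^4/U}\tau(h)\ll \frac{V^4(\log V)^{3/2}}{U^{1/8}}.\end{equation}

From now on $P$ is large, $L=\log P$, $T=\log L$, and
\[ c=10^{-5},\quad i_0=10^{12},\quad k=100i_0,\quad \Lambda=L^{c/10},\quad R=\Lambda^k,\quad Z_0=R^6,\quad Z_1=\exp(L^{10c}).\]
Thus $\Lambda^{i_0}=L^{10^6}$, and $\log\Lambda$, $\log R$, $\log Z_0$ are all $\asymp T$. Let $\cG$ be the set of positive integers with no prime factor in $(Z_0,Z_1]$. These are the integers with a gap. The upper bound sieve gives
\begin{equation}\label{gap} |\cG\cap[1,x]|\ll xTL^{-10c}\qquad(x\ge P).\end{equation}
Let $\cP_i$ be the set of primes in $(\Lambda^i,\Lambda^{i+1}]$. We will count solutions of \eqref{six} with the $y_i$ in the set $\cY$ of positive integers having a prime factor in each of $\cP_1,\dots,\cP_k$.

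Most of the lemmas are needed for a larger class of sets. For $P^{9/10}\le V\le P$, call $\cB$ a \emph{good set of height $V$} if
\[ \cB=\{y\le V: y\in\mathcal C,\ y\text{ has a prime factor in }\cP_i\},\]
where $i\in\{i_0,i_0+1\}$ and the set $\mathcal C\subseteq\mathbb N$ satisfies $y\in\mathcal C\Leftrightarrow py\in\mathcal C$ for all $p\in\cP_i$. For example, $\cY\cap[1,V]$ is good. We fix a good set until the end of Lemma~\ref{reflection}, and all implied constants are independent of it.

Put $Y=V^2$ and $f(\alpha)=\sum_{y\in\cB}e(\alpha y^4)$. Let $\nu(h)=\nu(-h)$ be the number of $\y\in\cB^4$ giving the value $h$. To keep track of small values of $h$, let $\Phi(t)=(\sin\pi t/\pi t)^2$ and define, for $0\le U\le L^{24}$,
\[ \nu_U(h)=\nu(h)\Phi\Bigl(\frac{Uh}{4Y^2}\Bigr),\qquad \gamma_U(q)=\frac1{qV^4}\int_{-1}^1(1-|u|)\sumr_{a\bmod q}\Bigl|f\Bigl(\frac aq+\frac{uU}{4V^4}\Bigr)\Bigr|^4du.\]
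Then $0\le\nu_U\le\nu$, and $\nu_U(h)\gg\nu(h)$ when $U|h|\le2Y^2$. Orthogonality gives
\begin{equation}\label{expand} A_U(d):=V^{-4}\sum_{h\equiv0\bmod d}\nu_U(h)=\sum_{qr=d}\frac{\gamma_U(q)}r,\qquad \gamma_U(q)\ge0.\end{equation}
We omit the subscript when $U=0$.

\begin{lemma}\label{level} We have
\[ \sum_{q\le R}\gamma_U(q)\ll(1+U)^{-1/4}\qquad\text{and}\qquad\sum_{R<q\le Y/R}\gamma_U(q)\ll L^{-50}.\]
\end{lemma}

\begin{proof} Given $y_2,y_3,y_4$, confining $h$ to an interval of length $V^4/(1+U)$ confines $y_1$ to an interval of length at most $V(1+U)^{-1/4}$. Splitting into residue classes and using $\Phi(t)\ll(1+t^2)^{-1}$, we get $A_U(d)\ll\varrho(d)(1+U)^{-1/4}$ for $d\le2R$. The first bound follows, since \eqref{expand} gives $\sum_{q\le R}\gamma_U(q)\le2\sum_{R<d\le2R}A_U(d)$ and $\sum_{R<d\le2R}\varrho(d)\ll1$.

For the second bound, let $\ell(y)$ be the least prime factor of $y$ in $\cP_i$, or $\lfloor P\rfloor$ if there is none. The elements of $\cB$ are uniquely written as $py$ with $p\in\cP_i$, $y\le V/p$, $y\in\mathcal C$ and $\ell(y)\ge p$. Cover $\cP_i$ by at most $L$ intervals $(H,2H]$ with $L^{10^6}\le H\le R^{1/50}$. For one such interval put $B=V/H$ and, for each modulus $q$,
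\[ g(a)=\max_{t\le B,\ s\le P}\Bigl|\sum_{y\le t,\ y\in\mathcal C,\ \ell(y)\ge s}e(ay^4/q)\Bigr|.\]
By partial summation, this interval contributes $\ll L^{24}\sum_{H<p\le2H}g(ap^4)$ to $f(a/q+\beta)$ when $|\beta|\le L^{24}V^{-4}$. It therefore suffices to prove
\begin{equation}\label{block} \sum_{R<q\le Y/R}\frac1q\sumr_{a\bmod q}\Bigl(\sum_{H<p\le2H}g(ap^4)\Bigr)^4\ll V^4L^{-150}.\end{equation}

Let $N_1(q)$ count $y,y'\le B$ with $q\mid y^4-y'^4$, and let $N_2(q)$ count $\y\in[1,B]^4$ with $q\mid h$. Each of the conditions $y\le t$ and $\ell(y)\ge s$ can be detected by a Fourier integral whose kernel is $\ll\min(P,\|\theta\|^{-1})$, uniformly in $s,t$. H\"older's inequality and orthogonality then give
\begin{equation}\label{maximal} \sum_{a\bmod q}g(aj)^{2l}\ll L^{4l}qN_l\bigl(q/(q,j)\bigr)\qquad(l=1,2).\end{equation}
Since $Y/R\le B^2$, the bound \eqref{tau} gives
\begin{equation}\label{N2} \sum_{q\le Y/R}N_2\bigl(q/(q,j)\bigr)\ll\tau(j)B^4L.\end{equation}
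We also have
\begin{equation}\label{N1} N_2(r)\le B^2N_1(r)\ll B^4r^{-1/13}\qquad(r\le Y).\end{equation}
The first inequality is clear on writing both counts as moments of $\sum_{y\le B}e(ay^4/r)$. For $r\le B$ the bound for $S(q,a)$ gives $N_1(r)\ll B^2r^{-1/2}\tau(r)$. For $B<r\le Y\le B^3$, Weyl's inequality \cite[Lemma 2.4]{V97} gives
\[ N_1(r)\ll B^{2+\varepsilon}r^{-1}\sum_{d\mid r}d\,(d^{-1}+B^{-1})^{1/4}\ll B^{7/4+2\varepsilon},\]
which proves \eqref{N1}.

As $\omega(q)\le L$, the primes $p\mid q$ contribute $\ll L^3\cdot L^8\cdot H\cdot B^4L=L^{12}V^4H^{-3}$ to \eqref{block}, by H\"older's inequality, \eqref{maximal} and \eqref{N2}. For the other primes, let $\Pi$ be the number of primes in $(H,2H]$, and define an operator on functions on $(\mathbb Z/q\mathbb Z)^\times$ by
\[ \mathcal Tu(a)=\Pi^{-1}\sum_{H<p\le2H,\ p\nmid q}u(ap^4).\]
Its eigenvalues are $\lambda(\chi)=\Pi^{-1}\sum_{H<p\le2H}\chi(p)^4$. Cauchy--Schwarz gives $(\mathcal Tg)^2\le\mathcal T(g^2)$, so it remains to bound
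\begin{equation}\label{operator} H^4\sum_{R<q\le Y/R}q^{-1}\|\mathcal T(g^2)\|_2^2,\end{equation}
with norms taken for counting measure.

Put $\eta=L^{-100}$. Call a primitive character $\psi$, and also its conductor, exceptional if $|\sum_{H<p\le2H}\psi(p)|>\eta\Pi/2$. For $H\le Q\le Y$, let $l\le L$ be least with $(2H)^l\ge Q^2$. The multiplicative large sieve, applied to the $l$th power of the sum over $p$, bounds the number of exceptional characters of conductor at most $Q$ by
\[ \ll\frac{(2H)^l\,l!\,\Pi^l}{(\eta\Pi/2)^{2l}}\le L^{203l}\le H^{l/1000}\ll Q^{1/100}.\]
For $q$ divisible by an exceptional conductor $r>H$ we use only $\|\mathcal T\|\le1$. Cauchy--Schwarz with \eqref{tau} and \eqref{N1} gives
\[ \sum_{q\le Y/R,\ r\mid q}N_2(q)\ll\frac{B^2Y}{Rr}+\sum_{\substack{\y\in[1,B]^4\\ h\ne0,\ r\mid h}}\tau(h)\ll B^4L^{3/2}r^{-1/26}.\]
Summing over exceptional $r>H$, we find that these $q$ contribute $\ll V^4L^{10}H^{-1/40}$ to \eqref{operator}.

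Now take any other $q$. If $|\lambda(\chi)|>\eta$ then, as $\omega(q)\le\eta\Pi/2$, the character $\chi^4$ is induced by an exceptional character, whose conductor must be at most $H$. There are at most $2\cdot4^{\omega(q)}H^2$ such $\chi$. Parseval's identity and \eqref{maximal} give
\[ \|\mathcal T(g^2)\|_2^2\le\eta^2\|g^2\|_2^2+\frac{2\cdot4^{\omega(q)}H^2}{\varphi(q)}\|g^2\|_1^2\ll\eta^2L^8qN_2(q)+4^{\omega(q)}H^2L^9qN_1(q)^2.\]
By \eqref{N2}, the first term contributes $\ll V^4L^{-191}$ to \eqref{operator}. For the second, write $N_1(q)=\lfloor B\rfloor+N_1'(q)$. By H\"older's inequality and the usual moments of $\tau$,
\[ \sum_qN_1'(q)\le\sum_{y\ne y'}\tau(y-y')\tau(y+y')\tau(y^2+y'^2)\ll B^2L^{10}.\]
Also $4^{\omega(q)}N_1'(q)\ll B^2R^{-1/14}$ for $R<q\le Y$, by \eqref{N1}. Hence
\[ \sum_{R<q\le Y/R}4^{\omega(q)}N_1(q)^2\ll B^2YL^3/R+B^4L^{10}R^{-1/14}\ll B^4L^{10}R^{-1/14},\]
and the second term contributes $\ll V^4L^{19}H^2R^{-1/14}\le V^4L^{19}/H$. This proves \eqref{block}. \end{proof}

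We next bound the number of divisors of $h$ in a window around $Y$ of logarithmic length $\asymp T$. Let $\cW$ be the set of pairs of integers $(m,n)$ with $Y/R^2\le m,n\le YR^2$.

\begin{lemma}\label{window} We have
\[ \sum_{(m,n)\in\cW}\nu_U(mn)\ll V^4T(1+U)^{-1/4}\qquad\text{and}\qquad\sum_{(m,n)\in\cW\cap\cG^2}\nu(mn)\ll V^4L^{-c}.\]
\end{lemma}

\begin{proof} If $h=mn$ has no prime factor above $Z_0$, then it has a divisor $d\in(P^{1/2},P^{1/2}Z_0]$ with the same property. The sum of $\varrho(d)$ over such $d$ is $\ll P^{-1/(2\log Z_0)}L^{O(1)}$ by Rankin's trick. By Cauchy--Schwarz and \eqref{tau}, these pairs contribute $\ll V^4L^{-50}$.

Put $Q_j=Z_0^{2^j}$, and consider the pairs for which the least prime factor $p>Z_0$ of $h$ lies in $(Q_j,Q_{j+1}]$. There are $O(T)$ relevant $j\ge0$. By symmetry we may assume $p\mid n$. Then $n'=n/p$ lies in $[Y/(R^2Q_j^2),YR^2/Q_j]$ and has no prime factor in $(Z_0,Q_j]$. Moreover $h$ and $n'$ determine the pair.

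We sift $h$ by the primes in $(Z_0,Q_j^{1/4}]$. The fundamental lemma \cite[Theorem 19.1]{Kou} provides upper bound sieve weights $|\lambda_l|\le1$, supported on products $l\le Q_j^{1/2}$ of these primes, with $\sum\lambda_l/l\ll2^{-j}$. Our pairs contribute at most $2V^4\sum_{n'}\sum_l\lambda_lA_U(n'l)$. The products $n'l$ are distinct and at most $Y/R$, so by Lemma~\ref{level} the terms of \eqref{expand} with $q>R$ contribute $\ll V^4L^{-49}$. A divisor $q\le R$ of $n'l$ divides $n'$. So the remaining terms contribute
\[ \ll V^42^{-j}\sum_{q\le R}\gamma_U(q)\sum_r\frac1r,\]
where $r$ runs over the integers in $[Y/(R^3Q_j^2),YR^2/Q_j]$ with no prime factor in $(Z_0,Q_j]$.

The sum over $r$ is $O(T)$. Indeed, if $Q_j\le P^{1/2}$ it splits into $O(2^jT)$ dyadic ranges, each contributing $O(2^{-j})$ by the sieve. If $Q_j>P^{1/2}$ it is at most the product of $(1-1/p)^{-1}$ over $p\le Z_0$ and $Q_j<p\le Y$. Thus the total for a given $j$ is $\ll V^4(2^{-j}T(1+U)^{-1/4}+L^{-49})$, and summing over $j$ gives the first bound. If $m,n\in\cG$ then $Q_{j+1}>Z_1$, so $2^{-j}\ll TL^{-10c}$, which gives the second. \end{proof}

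The next lemma will show that divisors are evenly spread when there are many prime factors. Fix a real even Schwartz function $\psi$ whose Fourier transform $\int\psi(u)e^{-i\theta u}du$ is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. For $\Theta\ge2$ put
\[ \psi_\Theta(u)=\Theta\psi(\Theta u),\qquad D_n(u)=\sum_{d\mid n}\psi_\Theta'(u-\log d).\]

\begin{lemma}\label{derivative} There is an absolute constant $C$ such that, for $x\ge3$,
\[ \sumf_{n\le x}\frac{2^{\omega(n)/2}\|D_n\|_\infty}n\ll\Theta^C(\log x)^{5/3}.\]
\end{lemma}

\begin{proof} For $0<s\le1$ let $\varpi(s)=\sum_pp^{-1-s}\log p$, so that $1/s\ll\varpi(s)\le1/s+C_0$ with absolute constants. In the rest of this proof, implied constants may contain a fixed power of $\Theta$. Let $v=\log p$, where the prime $p$ is chosen with probability $p^{-1-s}\log p/\varpi(s)$. Put
\[ I(s)=\sumf_n\frac{2^{\omega(n)/2}\|D_n\|_6}{n^{1+s}},\qquad J_n^2=\int_{-\Theta}^{\Theta}(\theta^2+s)\Bigl|\sum_{d\mid n}d^{i\theta}\Bigr|^2d\theta.\]
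For $p\nmid n$ we have $D_{np}=D_n+D_n(\cdot-\log p)$. Writing $\log n=\sum_{p\mid n}\log p$ therefore gives
\begin{equation}\label{diff} -I'(s)\le\sqrt2\,\varpi(s)\sumf_n\frac{2^{\omega(n)/2}}{n^{1+s}}\,\mathbb E\|D_n+D_n(\cdot-v)\|_6.\end{equation}

Write $D=D_n$. Since $D=D*\psi_{2\Theta}$, we have $\|D\|_\infty\ll\|D\|_6\ll\|D\|_2\ll J_n$, and $|D|^b\ll|D|^b*|\psi_{2\Theta}|$ for $b=2,3,4$. The variable $v$ lies in any given unit interval with probability $O(s)$, so $\mathbb E|D(u-v)|^b\ll s\|D\|_b^b$. Hence, by H\"older's inequality,
\[ \mathbb E\int|D(u)|^{6-b}|D(u-v)|^b\,du\ll s\|D\|_{6-b}^{6-b}\|D\|_b^b\le s\|D\|_2^3\|D\|_6^3\qquad(b=2,3,4).\]
The standard bounds for $\zeta'/\zeta$ to the right of the $1$-line give $\mathbb Ee^{i\theta v}\ll s/|\theta|$ for $0<|\theta|\le\Theta$. The Fourier transform of $D$ contains a factor $\theta$, so Plancherel's theorem gives
\[ \|\mathbb ED(\cdot\pm v)\|_6\ll\|\mathbb ED(\cdot\pm v)\|_2\ll s^{1/2}J_n\le s^{1/3}J_n.\]
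Expanding the sixth power and using Young's inequality, we obtain
\begin{align*} \mathbb E\|D+D(\cdot-v)\|_6^6&\le2\|D\|_6^6+O\bigl(\|D\|_6^5s^{1/3}J_n+\|D\|_6^3sJ_n^3\bigr)\\ &\le\tfrac52\|D\|_6^6+O(s^2J_n^6).\end{align*}

Comparing Euler products gives, for $|\theta|\le\Theta$,
\[ \sumf_nn^{-1-s}\Bigl|\sum_{d\mid n}d^{i\theta}\Bigr|^2\ll\zeta(1+s)^2|\zeta(1+s+i\theta)|^2\ll\frac1{s^2(s^2+\theta^2)}.\]
So $\sum^\flat J_n^2n^{-1-s}\ll s^{-2}$, and Cauchy--Schwarz gives $\sum^\flat2^{\omega(n)/2}J_nn^{-1-s}\ll s^{-2}$. Now \eqref{diff} becomes
\[ -I'(s)\le\xi(1/s+C_0)I(s)+O(s^{-8/3}),\qquad\xi=\sqrt2\,(5/2)^{1/6}=1.647\ldots<5/3.\]
Multiplying by $s^\xi e^{\xi C_0s}$ and integrating from $s$ to $1$ gives $I(s)\ll s^{-5/3}$. Take $s=1/\log x$. \end{proof}

For $h\ge1$ let $\omega^*(h)=\sum_p\min(v_p(h),2)$, so that $\omega(m)+\omega(n)\le\omega^*(mn)$. Call $h$ \emph{rich} if $\omega^*(h)>1.96T$. Write $h=h_0h_1$, where $h_1$ is the largest divisor of $h$ composed of $2$ and the primes in $(Z_0,Z_1]$.

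\begin{lemma}\label{rich} There is an absolute constant $l_0$ with the following property. Let $\Psi\in C_c^\infty(\mathbb R)$, and for each $h$ let $\theta_h(n)\in[0,1]$ depend on $n$ only through $\gcd(n,h_1)$. Then
\[ \sum_{h\text{ rich}}\nu(h)\Bigl|\sum_{n\mid h}\theta_h(n)\Psi'(\log n)\Bigr|\ll V^4L^{-1/100}\bigl(\|\Psi\|_1+\|\Psi^{(l_0+1)}\|_\infty\bigr).\]
\end{lemma}

\begin{proof} Choose $\Theta$ with $\Theta^C=L^{1/1000}$, and $l_0$ with $\Theta^{l_0}\ge L^2$. The function $\psi$ has integral $1$ and all its higher moments vanish, so $\Psi'=\Psi*\psi_\Theta'+O(L^{-2}\|\Psi^{(l_0+1)}\|_\infty)$. Splitting according to $\gcd(n,h_1)$, we see that the inner sum is
\[ \ll\tau(h_1)\|D_{h_0}\|_\infty\|\Psi\|_1+L^{-2}\tau(h)\|\Psi^{(l_0+1)}\|_\infty.\]
The second term is acceptable by \eqref{tau}. The function $F(h)=2^{\omega^*(h)/2}\tau(h_1)\|D_{h_0}\|_\infty$ satisfies the hypothesis of Lemma~\ref{NT}, and Lemma~\ref{derivative} gives $\sum^\flat_{n\le4V}F(n)/n\ll(\log Z_1)^3\Theta^CL^{5/3}$. Hence
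\[ \sum_{h\text{ rich}}\nu(h)\tau(h_1)\|D_{h_0}\|_\infty\le2^{-0.98T}\sum_{h\ge1}\nu(h)F(h)\ll V^4L^{2/3+0.0013-0.98\log2}.\]
This suffices, because $0.98\log2>0.679$. \end{proof}

\begin{lemma}\label{poor} The sum of $\nu(mn)$ over the pairs $(m,n)\in\cW$ such that $mn$ is not rich and either both or neither of $m,n$ lie in $\cG$ is $\ll V^4L^{-c}$. \end{lemma}

\begin{proof} By Lemma~\ref{window} we may suppose that neither lies in $\cG$, and by symmetry that $\omega(n)\le0.98T$. Dividing $n$ by one of its prime factors in $(Z_0,Z_1]$ gives $n'\in[Y/(R^2Z_1),Y/R]$ with $\omega(n')\le0.98T$. At most $\omega(h)\le2T$ pairs give the same $h$ and $n'$. By \eqref{expand} and Lemma~\ref{level}, our sum is
\[ \ll V^4T\sum_{n'}A(n')\ll V^4T\Bigl(L^{-49}+\sum_{\substack{Y/(R^3Z_1)\le r\le Y\\ \omega(r)\le0.98T}}\frac1r\Bigr).\]
The last sum consists of $O(L^{10c})$ dyadic ranges. Since $\sum_{r\le x}0.98^{\omega(r)}\ll x(\log x)^{-0.02}$, each contributes $\ll0.98^{-0.98T}L^{-0.02}\le L^{-20c}$. \end{proof}

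We now turn to the moduli $q>Y/R$, which Lemma~\ref{level} does not reach. Because $\cG$ is sparse, moduli in $\cG$ can be taken beyond $Y$ before the solutions of $h=0$ matter.

\begin{lemma}\label{bounded} We have
\[ \sum_{q\le Y/\Lambda}\gamma(q)\ll1\qquad\text{and}\qquad\sum_{q\in\cG,\ q\le Y\Lambda^9}\gamma_U(q)\ll(1+U)^{-1/4}+L^{-c}.\]
\end{lemma}

\begin{proof} By Lemma~\ref{level} we need only consider $q>Y/R$. If such a $q$ lies in $\cG$, then so does every multiple $qr\le Y\Lambda^{10}$, since $r\le Z_0$. Thus \eqref{expand} gives
\[ T\sum_{q\in\cG,\ Y/R<q\le Y\Lambda^9}\gamma_U(q)\ll\sum_{d\in\cG,\ Y\Lambda^9<d\le Y\Lambda^{10}}A_U(d).\]
On the right, $h=0$ contributes $O(L^{-c})$ by \eqref{gap}, and $0<|h|\le Y^2/R$ contributes $O(L^{-c})$ by \eqref{tau}. In the other terms $(|h|/d,d)\in\cW$, and Lemma~\ref{window} gives the second bound. The first follows in the same way from the sum of $A(d)$ over all $Y/\Lambda<d\le Y$, to which $h=0$ contributes $O(1)$. \end{proof}

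Exchanging a divisor with its cofactor now improves these bounds in two ranges.

\begin{lemma}\label{reflection} We have
\[ \sum_{\substack{q\notin\cG\\ \Lambda^{-8}\le q/Y\le\Lambda^{-2}}}\gamma(q)+\sum_{\substack{q\in\cG\\ \Lambda^2\le q/Y\le\Lambda^8}}\gamma(q)\ll\frac1T.\]
\end{lemma}

\begin{proof} Fix a smooth $\kappa\ge0$ which is supported in $[1,9]$ and equals $1$ on $[2,8]$. Put
\[ K_\pm(x)=\kappa\Bigl(\pm\frac{\log(x/Y)}{\log\Lambda}\Bigr),\qquad k_\pm(x)=-xK_\pm'(x),\qquad E=\sum_{d\notin\cG}A(d)k_-(d)+\sum_{d\in\cG}A(d)k_+(d).\]
Note that $k_\pm\ll1/T$. We evaluate $E$ in two ways.

First we use \eqref{expand}. Comparison with an integral gives
\[ \sum_rk_\pm(qr)/r=K_\pm(q)+O(1/T),\]
and the sum vanishes when $q$ lies above the support of $K_\pm$. By Lemma~\ref{bounded},
\[ \sum_dA(d)k_-(d)=\sum_q\gamma(q)K_-(q)+O(1/T).\]
We similarly have
\[ \sum_{d\in\cG}A(d)k_\pm(d)=\sum_{q\in\cG}\gamma(q)K_\pm(q)+O(1/T).\]
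Here the condition $r\in\cG$ is automatic when $q>Y/R$. The terms with $R<q\le Y/R$ contribute $O(L^{-50})$ by Lemma~\ref{level}, and those with $q\le R$ contribute $O(L^{-c})$ by Lemma~\ref{level} and \eqref{gap}. Combining these formulas gives
\begin{equation}\label{first} E=\sum_{q\notin\cG}\gamma(q)K_-(q)+\sum_{q\in\cG}\gamma(q)K_+(q)+O(1/T).\end{equation}

Second, we use the definition of $A(d)$. The term $h=0$ contributes $O(\Lambda^{-1})$ to $E$, using \eqref{gap} for the second sum. The terms $0<|h|\le2Y^2L^{-24}$ contribute $O(L^{-1})$ by \eqref{tau}. Therefore
\[ E=\frac2{V^4}\sum_{h>2Y^2L^{-24}}\nu(h)\sum_{mn=h}\bigl(k_-(n)1_{n\notin\cG}+k_+(m)1_{m\in\cG}\bigr)+O(1/T),\]
and only pairs in $\cW$ contribute. The rich $h$ contribute $O(TL^{-1/100})$, by Lemma~\ref{rich} with $\Psi(u)=K_\pm(e^u)$. For the other $h$, Lemma~\ref{poor} lets us keep only the pairs with $1_{n\notin\cG}=1_{m\in\cG}$, at a cost $O(L^{-c})$. Since $\log(m/Y)+\log(n/Y)=\log(h/Y^2)$, we have
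\[ k_-(n)+k_+(m)=\frac1{\log\Lambda}\Bigl(\kappa'\Bigl(-\frac{\log(n/Y)}{\log\Lambda}\Bigr)-\kappa'\Bigl(\frac{\log(m/Y)}{\log\Lambda}\Bigr)\Bigr)\ll\frac{|\log(h/Y^2)|}{T^2}.\]
Split into ranges $Y^2/U<h\le2Y^2/U$, with $1\le U\le L^{24}$ a power of $2$. By Lemma~\ref{window} the remaining pairs contribute $\ll T^{-1}\sum_UU^{-1/4}\log2U\ll1/T$. Thus $E\ll1/T$, and the lemma follows because all the summands in \eqref{first} are nonnegative. \end{proof}

The definition of $\cY$ is chosen so that every remaining modulus can be moved into one of these two ranges.

\begin{lemma}\label{rescale} If $P/L\le V\le P$ and $\cB=\cY\cap[1,V]$, then
\[ \sum_{R<q\le Y\Lambda^{-2}}\gamma(q)+\sum_{q\in\cG,\ R<q\le Y\Lambda^8}\gamma(q)\ll\frac1T.\]
\end{lemma}

\begin{proof} By Lemmas~\ref{level} and~\ref{reflection} it suffices to bound, for each $1\le j\le k$, the sum of $\gamma(q)$ over
\[ \mathcal Q=\{q\notin\cG:\Lambda^{-8-2j}\le q/Y\le\Lambda^{-4-2j}\}\cup\{q\in\cG:\Lambda^{2-2j}\le q/Y\le\Lambda^{6-2j}\}.\]
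We may assume $\omega(q)\le T^2$, because by \eqref{tau} the other $q$ contribute at most $2^{-T^2}\sum_{q\le Y\Lambda^8}\tau(q)A(q)\ll2^{-T^2}L^3$.

Dividing each $y\in\cB$ by its least prime factor in $\cP_j$ gives $f(\alpha)=\sum_{p\in\cP_j}f_p(\alpha p^4)$. Here $f_p$ is the Weyl sum over the integers up to $V/p$ that have a prime factor in each $\cP_i$ with $i\le k$, $i\ne j$, and none in $(\Lambda^j,p)$. This is a good set of height $V/p$, since one of $i_0,i_0+1$ differs from $j$. Let $\gamma^{(p)}$ be its function $\gamma$. With $Y/p^2$ in place of $Y$, every $q\in\mathcal Q$ lies in one of the two ranges of Lemma~\ref{reflection}.

Since $\sum_{p\in\cP_j}1/p\ll1$, H\"older's inequality gives
\[ |f(a/q)|^4\ll\sum_{p\nmid q}p^3|f_p(ap^4/q)|^4+T^6\sum_{p\mid q}|f_p(ap^4/q)|^4,\]
where $p$ runs over $\cP_j$. Summing over $a$, we get
\[ \gamma(q)\ll\sum_{p\nmid q}\frac{\gamma^{(p)}(q)}p+T^6\sum_{p\mid q}\frac{\gamma^{(p)}\bigl(q/(q,p^4)\bigr)}{p^4}.\]
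The first term sums over $\mathcal Q$ to $O(1/T)$ by Lemma~\ref{reflection}. The map $q\mapsto q/(q,p^4)$ is at most five-to-one and preserves $\cG$, so the second term sums to $O(T^6\Lambda^{-3})$ by Lemma~\ref{bounded}. \end{proof}

We can now count solutions of \eqref{six}. By Mertens' theorem the density of $\cY$ tends to $\delta=1/(k+1)!$ as $P\to\infty$. Let $b(q)$ be $1$, $0$ or $2$ according as $q$ is odd, $q\equiv2\pmod4$ or $4\mid q$, so that $|\sum_{x\bmod q}e(ax^2/q)|^2=b(q)q$ for $(a,q)=1$. Put $\fS=\sum_qb(q)\fa(q)$ and $X=P^2$.

\begin{lemma}\label{count} Let $W$ be a fixed continuous function with compact support in $(0,\infty)^2\times(0,1)^4$. The sum of $W(x_1/X,x_2/X,\y/P)$ over the solutions of \eqref{six} with $x_1\ne x_2$ and $\y\in\cY^4$ is
\[ \delta^4\fS P^4\int_{(0,1)^4}\int_0^\infty W\Bigl(\frac t2+\frac{h(\y)}{2t},\frac t2-\frac{h(\y)}{2t},\y\Bigr)\frac{dt}{2t}\,d\y+o(P^4).\]
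\end{lemma}

\begin{proof} Putting $n=x_1+x_2$, the solutions correspond to pairs $(n,\y)$ with $h\ne0$ and $h\equiv n^2\pmod{2n}$. The weight is a continuous compactly supported function of $\log(n/X)$ and $\y/P$. Fix $\Psi\in C_c^\infty(\mathbb R)$ and a box $\cI=\prod_j(t_j,t_j']$ with $0<t_j<t_j'\le1$, and let implied constants depend on them. Put
\[ M(x)=\sum_{\y\in\cY^4\cap P\cI,\ h\ne0}\ \sum_{n:\ h\equiv n^2\bmod2n}\Psi\Bigl(\log\frac nx\Bigr).\]
By uniform approximation of the weight, it suffices to prove that $M(X)/P^4\to\frac12\delta^4\fS\operatorname{vol}(\cI)\int\Psi$.

Let $X'=X\Lambda^{-3}$. We first show that $M(X)=M(X')+o(P^4)$, using the preceding lemmas with $V=P$ and $\cB=\cY\cap[1,P]$. For a divisor $n$ of a given $h$, the congruence depends only on the power of $2$ dividing $n$. The function $\Psi(u-\log X)-\Psi(u-\log X')$ is the derivative of a compactly supported function of $L^1$ norm $O(T)$. So by Lemma~\ref{rich} the terms with $|h|$ rich contribute $o(P^4)$ to $M(X)-M(X')$.

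The other terms contribute $o(P^4)$ to $M(x)$ for both $x=X$ and $x=X'$. To see this, use \eqref{tau} to discard $|h|\le2X^2L^{-24}$, and Lemma~\ref{poor} to assume that one of $n$ and $|h|/n$ lies in $\cG$. In a range $X^2/U<|h|\le2X^2/U$, each of these two numbers is confined to $O(1)$ dyadic intervals inside $[X/R,X\Lambda^4]$. For such an interval, \eqref{expand}, \eqref{gap} and Lemma~\ref{level} give
\[ \sum_{d\in\cG,\ D<d\le2D}A_U(d)\ll L^{-c}+\sum_{q\in\cG,\ R<q\le X\Lambda^8}\gamma_U(q).\]
The left side is $\ll U^{-1/4}+L^{-c}$ by Lemma~\ref{bounded}. It is also $\ll1/T$, by $A_U\le A$, the same inequality for $U=0$, and Lemma~\ref{rescale}. Summing the smaller of the two bounds over the powers of two $U\le L^{24}$ gives $O(T^{-1}\log T)$, as required.

It remains to evaluate $M(X')$. Including the terms $h=0$ changes it by $O(P^2X')=o(P^4)$. For $q\mid2n$ and $(a,q)=1$, the number $e(-an^2/q)$ equals $-1$ if $n$ is odd and $q$ is even, and equals $1$ otherwise. Denote this sign by $\epsilon(n,q)$. By orthogonality, $M(X')/P^4=\sum_q\gamma_\cI(q)w(q)+o(1)$, where
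\[ \gamma_\cI(q)=\frac1{qP^4}\sumr_{a\bmod q}\ \sum_{\y\in\cY^4\cap P\cI}e(ah/q),\qquad w(q)=\sum_{n:\ q\mid2n}\epsilon(n,q)\frac q{2n}\Psi\Bigl(\log\frac n{X'}\Bigr).\]
The weight $w(q)$ is bounded, vanishes unless $q\ll X'$, and tends to $\frac12b(q)\int\Psi$ for each fixed $q$. The sum over $\y$ is a product of four Weyl sums, each a difference of two sums over initial segments of $\cY$. H\"older's inequality and Lemma~\ref{rescale}, at the heights $t_jP$ and $t_j'P$, show that the terms $q>R$ contribute $O(1/T)$.

For $q\le R$, expand
\[ 1_\cY(y)=\prod_{i\le k}\Bigl(1-\prod_{p\in\cP_i}1_{p\nmid y}\Bigr)\]
into $2^k$ terms, each of which sifts $y$ by primes at most $R\Lambda$. Let $\mu(a/q)$ be the mean value of the periodic function $1_\cY(y)e(ay^4/q)$. The fundamental lemma, applied with level $P^{1/2}$ in each class modulo $q$, shows that the sum of this function over an interval $I\subseteq[1,P]$ is $|I|\mu(a/q)+O(PR^{-4})$. Hence
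\[ \gamma_\cI(q)=\operatorname{vol}(\cI)\,q^{-1}\sumr_{a\bmod q}|\mu(a/q)|^4+O(R^{-4}).\]
For each of the $2^k$ terms the mean value factors over primes. The factor at $p^j\,\|\,q$ is a normalized Gauss sum, possibly restricted to $p\nmid y$. In either case it is $O(p^{-1/2})$ for $j=1$ and $O(p^{-j/4})$ in general. So $q^{-1}\sum^*_a|\mu(a/q)|^4$ has a summable majorant independent of $P$. For fixed $q$ we have $\mu(a/q)\to\delta S(q,a)/q$, and dominated convergence completes the proof. \end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Let $G=x^2\pm y^4-z^4$, and call $n$ admissible if it avoids the six classes listed for that sign. For $m\ge1$ put
\[ \sigma_m(n)=m^{-2}\#\{(x,y,z)\bmod m:G\equiv n\},\qquad\fS_m=\sum_{q\mid m}b(q)\fa(q).\]
The function $\sigma_m$ has mean $1$ and mean square $\fS_m$.

We first show that $\sigma_m(n)$ is rarely small for admissible $n$. For odd $p$ the congruence $G\equiv n\pmod p$ has a nonzero solution. If $p\mid n$ take $(1,0,1)$. Otherwise use the Cauchy--Davenport theorem, noting that $\frac{p+1}2+2\cdot\frac{p+3}4-2=p$. By Hensel's lemma $\sigma_{p^j}(n)\ge p^{-2}$. For $p=2$, recall that $1+8\mathbb Z_2$ and $4+32\mathbb Z_2$ consist of squares and $1+16\mathbb Z_2$ consists of fourth powers. Every admissible class has a solution modulo $16$ with an odd variable, except for $n\equiv4$ in part (1). In that case take $z=0$ and $y\in\{0,2\}$ with $n+y^4\equiv4\pmod{32}$. Thus two variables can always be fixed modulo $32$ so that the equation is soluble in $\mathbb Z_2$ for the third, and $\sigma_{2^j}(n)\ge32^{-2}$.

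Given $p_0\ge2$, write $m=m_1m_2$, where $m_1$ is the part of $m$ composed of primes at most $p_0$. Then $\sigma_m=\sigma_{m_1}\sigma_{m_2}$. For admissible $n$ we have $\sigma_{m_1}(n)\ge2\eta$, with $\eta>0$ depending only on $p_0$. The variance of $\sigma_{m_2}$ is at most $\sum_{q>p_0}\fa(q)$. So the admissible $n$ with $\sigma_m(n)<\eta$ have density at most $4\sum_{q>p_0}\fa(q)$.

Next we choose a weight covering many dyadic ranges. Fix $J\ge4$, and put $\rho=16^{-J}/8$ and $P=(N/\rho)^{1/4}$. Let $\phi$ and $\chi$ be continuous functions with values in $[0,1]$, where $\phi$ is supported in $[-2\rho,2\rho]$ and equals $1$ on $[-\rho,\rho]$, while $\chi$ is supported in the first of the regions
\[ \{2^{-J}\le z\le\tfrac12,\ \tfrac z8\le y\le\tfrac z2\},\qquad\{2^{1-J}\le z\le\tfrac14,\ \tfrac z6\le y\le\tfrac z3\}\]
and equals $1$ on the second. Then $W_0(x,y,z)=\phi(G(x,y,z))\chi(y,z)1_{x>0}$ is continuous, and $x\asymp z^2$ on its support. The image under $G$ of the measure $W_0\,dx\,dy\,dz$ has density
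\[ \sigma_\infty(v)=\phi(v)\iint\frac{\chi(y,z)\,dy\,dz}{2\sqrt{v+z^4\mp y^4}},\]
which is $\ll J$ everywhere and $\gg J$ on $[-\rho,\rho]$, with absolute constants. Put $\mathfrak J=\int\sigma_\infty^2\ll\rho J^2$.

Let $r(n)$ be the sum of $W_0(x/P^2,y/P,z/P)$ over the solutions of $G=n$ with $y,z\in\cY$, and let $r_0(n)=\delta^2\sigma_\infty(n/P^4)\sigma_m(n)$. Keep $m$ and $J$ fixed and let $N\to\infty$. By the fundamental lemma, as above, $\cY$ is equidistributed modulo $m$ in intervals of length $\asymp P$. Hence
\[ \sum_nr(n)\ll JN,\qquad\sum_nr(n)r_0(n)\sim\sum_nr_0(n)^2\sim\delta^4\fS_m\mathfrak JP^4.\]

The sum $\sum_nr(n)^2$ is a weighted count of solutions of $G(x,y,z)=G(x',y',z')$, which is \eqref{six} after relabelling. Consider first the terms with $x=x'$. Since $y<z$ and $y'<z'$, the result of \cite{SW} shows that $(y,z)=(y',z')$ apart from $o(P^2)$ quadruples. These terms therefore contribute at most $\sum_nr(n)+o(N)$. By Lemma~\ref{count}, the terms with $x\ne x'$ contribute $\delta^4\fS\mathfrak JP^4+o(N)$. Here the integral is identified with $\mathfrak J$ by changing variables from $t=x+x'$ to the common value $v$ of $G$, which gives $dt/2t=dv/4xx'$. Altogether,
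\[ \sum_n\bigl(r(n)-r_0(n)\bigr)^2\ll N\bigl(J+J^2(\fS-\fS_m)\bigr)\]
for large $N$, with an absolute implied constant.

If $|n|\le N$ is not represented and $\sigma_m(n)\ge\eta$, then $r(n)=0$ and $r_0(n)\gg\eta J$. So the admissible integers that are not represented have upper density
\[ \ll\sum_{q>p_0}\fa(q)+\eta^{-2}\bigl(J^{-1}+\fS-\fS_m\bigr).\]
Let $J\to\infty$, then $m\to\infty$ through the factorials, and finally $p_0\to\infty$. This shows that the upper density is zero. \end{proof}

\end{document}
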